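\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\hM}{\hat{M}}
\newcommand{\hx}{\hat{x}}
\newcommand{\hp}{\hat{p}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[An $L^1$ almost flat manifold theorem]{An $L^1$ almost flat manifold theorem and the total scalar curvature of nonnegatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

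\begin{abstract}
We show that Gromov's almost flat manifold theorem remains true when the curvature is small only in $L^1$, provided the sectional curvature is bounded below. No bound on the volume is assumed. In particular, a closed almost nonnegatively curved $n$-manifold is either an infranilmanifold or has average scalar curvature at least $\varepsilon(n)/\diam^2$. We also prove that a complete manifold of nonnegative sectional curvature is flat if the average of its scalar curvature over balls of radius $r$ is $o(r^{-2})$. The exponent $1$ and the decay rate are optimal, and the lower bound on sectional curvature cannot be replaced by one on Ricci curvature.
\end{abstract}

\maketitle

\section{Introduction}

Few restrictions are known to hold for all Riemannian manifolds of nonnegative sectional curvature. The main ones come from the work of Cheeger and Gromoll \cite{ChGr} and from Gromov's Betti number theorem \cite{Gr2} (cf. \cite{Wi}). Much of what is known beyond these results assumes a group of isometries, as in Galaz-Garc\'ia's classification of fixed-point homogeneous manifolds in dimensions $3$ and $4$ \cite{GG}. There, the manifold is recovered from the geometry of its orbit space. In the absence of symmetry, the role of the orbit space is taken by a collapsed limit, and the difficulty is that the manifold may hide topology, and curvature, over the singular points of that limit.

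In this paper we ask how little curvature a manifold with a lower curvature bound can carry. For surfaces the answer is given by the Gauss--Bonnet theorem. We give an answer in every dimension, with no assumption on symmetry or volume.

Let $|\Rm|$ be the function whose value at a point is the maximum of $|\sec|$ there, and write $\fint_A f=\frac{1}{\vol A}\int_A f$. Recall that an \emph{infranilmanifold} is a compact quotient of a simply-connected nilpotent Lie group by a discrete group acting freely and isometrically with respect to a left-invariant metric. We denote by $\omega_n$ the volume of the unit ball of $\RR^n$. Our main results are the following.

\begin{thmA}
Given $n\geq 2$ and $\Lambda\geq 0$, there is $\varepsilon=\varepsilon(n,\Lambda)>0$ such that every closed Riemannian $n$-manifold $M$ with
\[
\diam(M)^2\sec\geq-\Lambda
\qquad\text{and}\qquad
\diam(M)^2\fint_M|\Rm|\leq\varepsilon
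\]
is diffeomorphic to an infranilmanifold.
\end{thmA}

\begin{thmB}
Let $M$ be a complete $n$-manifold of nonnegative sectional curvature, let $p\in M$, and set
\[
\kappa(M)=\liminf_{r\to\infty}\; r^2\fint_{B(p,r)}\scal .
\]
\begin{itemize}
\item[(1)] For every $\delta>0$ there is $\varepsilon=\varepsilon(n,\delta)>0$ such that, if $\kappa(M)\leq\varepsilon$, then the universal cover $\tilde M$ satisfies $\vol B(\tilde p,R)\geq(1-\delta)\omega_nR^n$ for all $R>0$ and every $\tilde p$ over $p$.
\item[(2)] If $\kappa(M)=0$, then $M$ is flat.
\end{itemize}
\end{thmB}

Theorems A and B are proved in Sections \ref{S:closed} and \ref{S:open}, where we also give examples showing that they are sharp. To put them in context, recall that Gromov \cite{Gr1} and Ruh \cite{Ru} reached the conclusion of Theorem A when $\diam^2|\Rm|$ is small at every point. Dai, Petersen and Wei \cite{DPW} weakened this to smallness in $L^q$ for $q>n/2$, and Chen, Wei and Ye \cite{CWY} treated $q=n/2$ in terms of a Sobolev constant. Other versions assume an upper bound on sectional curvature \cite{Ka} or a noncollapsed universal cover \cite{HKRX}. For $q<n/2$, smallness in $L^q$ is not enough by itself, even for Ricci-flat metrics (cf. Example \ref{E:K3}). Theorem A says that a lower bound on sectional curvature brings the exponent down to $1$, in every dimension.

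Flatness theorems for open nonnegatively curved manifolds go back to Greene and Wu \cite{GW}. The results in \cite{GW,ESS,Dr,PT} assume pointwise decay of the curvature. Part (2) of Theorem B is the Riemannian counterpart of Ni's optimal gap theorem for K\"ahler manifolds of nonnegative bisectional curvature \cite{Ni}. Chan and Lee \cite{CL} obtained gap theorems with averaged decay conditions under the stronger hypothesis of nonnegative complex sectional curvature.

When the sectional curvature is almost nonnegative, the scalar curvature controls $|\Rm|$, and Theorem A gives a lower bound for the total scalar curvature.

\begin{cor}\label{C:scal}
There is $\varepsilon=\varepsilon(n)>0$ such that a closed $n$-manifold $M$ with $\diam(M)^2\sec\geq-\varepsilon$ is either diffeomorphic to an infranilmanifold or satisfies
\[
\diam(M)^2\fint_M\scal\geq\varepsilon .
\]
In particular, this inequality holds for every closed nonnegatively curved $n$-manifold that is not flat.
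\end{cor}

This complements Petrunin's upper bound for the integral of the scalar curvature \cite{Pe}. See \cite{LP,Li,JL} for recent work on curvature integrals under a lower curvature bound.

Lott \cite{Lo} asked whether the $\hat A$-genus of an almost nonnegatively curved spin manifold must vanish. We do not settle this question. Corollary \ref{C:scal} answers it, however, as soon as the scalar curvature is bounded in $L^q$ for some $q>1$.

\begin{cor}\label{C:psc}
Given $n\geq3$, $q>1$ and $A>0$, there is $\varepsilon>0$ with the following property. If a closed $n$-manifold $M$ satisfies
\[
\diam(M)^2\sec\geq-\varepsilon
\qquad\text{and}\qquad
\diam(M)^2\Big(\fint_M|\scal|^q\Big)^{1/q}\leq A,
\]
then either $M$ is diffeomorphic to an infranilmanifold or its metric is conformal to one of positive scalar curvature. If $M$ is spin, then $\hat A(M)=0$.
\end{cor}

All of these results rest on the following local statement, proved in Section \ref{S:local}. It says that collapse with small average curvature can always be unwrapped.

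\begin{thmC}
Given $n\geq2$, $\Lambda\geq0$ and $\delta>0$, there is $\varepsilon>0$ with the following property. Let $M$ be a complete $n$-manifold with $\sec\geq-\Lambda$, let $p\in M$, and suppose that $\fint_{B(p,20)}|\Rm|\leq\varepsilon$. Then there are a Riemannian $n$-manifold $\hM$, a local isometry $\pi:\hM\to M$ and a point $\hp\in\pi^{-1}(p)$ such that
\begin{itemize}
\item[(1)] the closed ball of radius $1/2$ about $\hp$ is compact;
\item[(2)] the ball $B(\hp,1/10)$ has volume at least $(1-\delta)\omega_n10^{-n}$ and is $\delta$-close, in the Gromov--Hausdorff sense, to the Euclidean ball of the same radius.
\end{itemize}
\end{thmC}

The proof of Theorem C is a count of geodesics. If the curvature is small on average, most geodesics from a suitable point are local minima of length. Two local minima can be deformed into each other only by passing over a geodesic of index one, and these are counted by the integral of the Jacobian of the exponential map. Up to a bounded factor, this Jacobian is an infinite product $\prod(1-\lambda_j)$, where the lower bound on sectional curvature makes every $\lambda_j$ nonnegative. Along a geodesic of index one, only one factor can then exceed $1$ in absolute value, so the Jacobian grows at most \emph{linearly} with the curvature. Hence there are few geodesics of index one, and the local minima are the sheets of a noncollapsed local cover.

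Counting geodesics by integrating the Jacobian goes back to Berger and Bott \cite{BB}, and homotopies through short paths are taken from Gromov's proof of the almost flat manifold theorem (cf. \cite{Gr1,BK}). To pass from Theorem C to Theorem A we smooth the metric by embedding the local cover in a Hilbert space, in the spirit of \cite{Fu,PWY}. Section \ref{S:tools} collects the tools that we need.

\section{Basic setup and tools}\label{S:tools}

Manifolds are connected and have dimension $n\geq2$. Paths are piecewise smooth, $cc'$ denotes $c$ followed by $c'$, and $c^{-1}$ is $c$ traversed backwards.

\subsection{Comparison in incomplete manifolds}
The manifold $\hM$ in Theorem C need not be complete. It will have a point $\hx$ whose exponential map is defined on the open unit ball. Then the closed balls of radius less than $1$ about $\hx$ are compact, and any two points of $B(\hx,1/4)$ are joined by a minimal geodesic. We will use Toponogov's theorem and the Bishop--Gromov inequalities only inside $B(\hx,1/4)$. They hold there with the usual proofs, which involve only the second variation along such minimal geodesics.

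We will also use the following result \cite{Gr1,Ru}.

\begin{thm}[Gromov, Ruh]\label{T:GR}
There is $\varepsilon_0(n)>0$ such that a closed $n$-manifold with $\diam^2|\sec|\leq\varepsilon_0(n)$ is diffeomorphic to an infranilmanifold.
\end{thm}

\subsection{Short homotopies}
Let $M$ be complete and fix $x\in M$. We write $c\sim_Lc'$ if the paths $c$ and $c'$ are homotopic, with fixed endpoints, through paths of length less than $L$. Given $y\in M$ and $0<r\leq L$, let $N(y;r,L)$ be the number of $\sim_L$-classes of paths from $x$ to $y$ that contain a path of length less than $r$. Let $m_j(y;r)$ be the number of geodesics from $x$ to $y$ with Morse index $j$ and length less than $r$.

\begin{lem}\label{L:Morse}
For almost every $y\in M$ and all $0<r\leq L$,
\[
m_0(y;r)-m_1(y;L)\;\leq\; N(y;r,L)\;\leq\; m_0(y;r).
\]
\end{lem}

\begin{proof}
By Sard's theorem we may assume that $y$ is a regular value of $\exp_x$. By Morse theory \cite[\S\S16--17]{Mi}, the space of paths from $x$ to $y$ of length less than $L$ has the homotopy type of a finite complex, with one $j$-cell for each geodesic of index $j$ in it. (Paths may be replaced by broken geodesics of constant speed, so it makes no difference whether one bounds length or energy.) The $\sim_L$-classes are the components of the $1$-skeleton. Such a class contains a path of length less than $r$ if and only if it contains one of the $m_0(y;r)$ vertices of length less than $r$. This gives the upper bound. The lower bound holds because adding an edge to a graph lowers by at most one the number of components meeting a given set of vertices.
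\end{proof}

\subsection{The Jacobian of the exponential map}
For $v\in T_xM$, let $\gamma_v(t)=\exp_x(tv)$, $0\leq t\leq1$, and let $\ind v$ be the Morse index of $\gamma_v$. Set
\[
J(v)=|\det (d\exp_x)_v|,\qquad
\theta(v)=|v|^2\int_0^1|\Rm|(\gamma_v(t))\,dt .
\]
By the area formula,
\begin{equation}\label{E:area}
\int_Mm_j(y;r)\,dy=\int_{\{|v|<r,\ \ind v=j\}}J(v)\,dv .
\end{equation}
Part (3) of the next lemma is the key estimate of the paper.

\begin{lem}\label{L:Jac}
Suppose that $\sec\geq-\Lambda$ and $|v|\leq13$. There is $C=C(n,\Lambda)$ such that the following hold.
\begin{itemize}
\item[(1)] If $\theta(v)\leq1$, then $\ind v=0$, and $(d\exp_x)_v$ differs from parallel translation along $\gamma_v$ by at most $3\theta(v)$ in operator norm.
\item[(2)] If $\ind v=0$, then $|J(v)-1|\leq C\theta(v)$.
\item[(3)] If $\ind v=1$, then $J(v)\leq C\theta(v)$.
\end{itemize}
\end{lem}

\begin{proof}
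In a parallel orthonormal frame of the normal bundle of $\gamma_v$, the Jacobi operator is a symmetric $(n-1)\times(n-1)$ matrix $R(t)$ with $\int_0^1\|R\|\leq\theta:=\theta(v)$. The normal part of $(d\exp_x)_v$ is $X(1)$, where $X''+RX=0$, $X(0)=0$ and $X'(0)=I$.

Suppose that $\theta\leq1$. A field $Y$ vanishing at both ends satisfies $\sup|Y|^2\leq\frac14\int|Y'|^2$, so the index form is positive. From $X(t)=tI-\int_0^t(t-s)R(s)X(s)\,ds$ and Gronwall's inequality we get $\|X(1)-I\|\leq\theta e^\theta$. This proves (1), and also (2) when $\theta\leq1$.

Now let $a=\sqrt\Lambda\,|v|$ and $Q=R+a^2I$, so that $Q\geq0$. Let $D=-d^2/dt^2+a^2$, with Dirichlet boundary conditions on $[0,1]$. The index form is the quadratic form of $D-Q$. Let $\lambda_1\geq\lambda_2\geq\cdots\geq0$ be the eigenvalues of the nonnegative operator $D^{-1/2}QD^{-1/2}$. Then $\ind v$ is the number of $\lambda_j$ greater than $1$. The scalar Green function $G$ of $D$ satisfies $G(t,t)\leq1/4$, so
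\begin{equation}\label{E:trace}
\sum_j\lambda_j=\int_0^1G(t,t)\tr Q(t)\,dt\leq\frac{n-1}{4}\,(\theta+a^2).
\end{equation}
We use the formula of Gelfand and Yaglom \cite{GY},
\begin{equation}\label{E:GY}
\det X(1)=\Big(\frac{\sinh a}{a}\Big)^{n-1}\prod_j(1-\lambda_j),
\end{equation}
where $\sinh a/a=1$ if $a=0$. We recall its proof. Let $X_z$ and $Z_z$ be the matrix solutions of $(D-zQ)U=0$ with $X_z(0)=0$, $X_z'(0)=I$, $Z_z(1)=0$ and $Z_z'(1)=-I$. Differentiating the equation in $z$ and integrating against $Z_z^T$ gives $\partial_zX_z(1)=-\int_0^1Z_z^TQX_z$. For small real $z$, the Green kernel of $D-zQ$ on the diagonal is $X_z(t)X_z(1)^{-1}Z_z(t)^T$. Hence
\[
\partial_z\log\det X_z(1)=-\tr\big((D-zQ)^{-1}Q\big)=-\sum_j\frac{\lambda_j}{1-z\lambda_j}.
\]
Thus the entire functions $\det X_z(1)$ and $(\sinh a/a)^{n-1}\prod(1-z\lambda_j)$ agree near $z=0$, hence at $z=1$.

It remains to treat $\theta>1$, which by (1) includes the case $\ind v=1$. If $\ind v=0$, then every factor $1-\lambda_j$ lies in $[0,1]$, so $J(v)\leq C$ and (2) follows. If $\ind v=1$, the same is true of every factor but the first, and $|1-\lambda_1|\leq\lambda_1$. Now \eqref{E:trace} and \eqref{E:GY} give (3).
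\end{proof}

\subsection{Smoothing a submanifold of a Hilbert space}
The construction in the next lemma is of a familiar kind (cf. \cite{FMN}). What matters for us is that it is local and involves no choices.

\begin{lem}\label{L:smooth}
There is $\eta=\eta(n)\in(0,1/50)$ with the following property. Let $H$ be a real Hilbert space, $P\subset H$ an $n$-dimensional subspace, and $S$ the graph of a $C^1$ map $f:\{a\in P:|a|<10\}\to P^\perp$ with $f(0)=0$ and $\|df\|\leq\eta$. Then there are a smooth $n$-dimensional submanifold $S'\subset H$ with $|\sec|\leq1$ and a $C^1$ local diffeomorphism $F:S\cap B(0,1)\to S'$ with $\|dF\|\leq2$.

Moreover, for $s\in S\cap B(0,1)$, the germ of $S'$ at $F(s)$ lies in the closed affine span of $S\cap B(s,3)$. This germ and the germ of $F$ at $s$ depend only on $S\cap B(s,3)$, naturally with respect to affine isometries between such spans.
\end{lem}

\begin{proof}
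Fix a smooth function $\chi:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[3,\infty)$. Let $\mathcal U=\{a+b:a\in P,\ b\in P^\perp,\ |a|<5,\ |b|<1/2\}$. For $u\in\mathcal U$, let $\mu_u$ be the probability measure on $S$ with density proportional to $\chi(|u-s|^2)$. The normalizing constant lies between two positive constants depending only on $n$. Let $\Pi_s$ be the orthogonal projection onto $T_sS$, let $\Pi_P$ be the one onto $P$, and put
\[
m(u)=\int s\,d\mu_u(s),\qquad A(u)=\int\Pi_s\,d\mu_u(s).
\]
These maps are smooth. Write $O(\eta)$ for a map that is bounded by $C(n)\eta$, together with its derivatives of order at most $3$. Since $\|\Pi_s-\Pi_P\|$ and $|(1-\Pi_P)s|$ are at most $C\eta$ on $S$, we have $A-\Pi_P=O(\eta)$ and $(1-\Pi_P)m=O(\eta)$, while $m$ itself is bounded in $C^3$ by $C(n)$. Let $\Pi(u)$ be the spectral projection of $A(u)$ for the part of the spectrum near $1$. By the Cauchy integral formula it is smooth in $u$, has rank $n$, and satisfies $\Pi-\Pi_P=O(\eta)$. Define
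\[
S'=\{u\in\mathcal U:(1-\Pi(u))(u-m(u))=0\}.
\]
For small $\eta$, the projection $1-\Pi_P$ is injective on the image of $1-\Pi(u)$. Applying it to the defining equation at $u=a+b$, we obtain an equivalent equation of the form $b=E(a,b)$ with $E=O(\eta)$. By the contraction principle, $S'$ is the graph of a smooth map $h=O(\eta)$ over $\{|a|<5\}$. The Gauss equation gives $|\sec|\leq1$ if $\eta$ is small. The nearest-point projection to $S'$ is smooth near $S\cap B(0,1)$, and its differential differs from $\Pi_P$ by at most $C\eta$. We let $F$ be its restriction to $S\cap B(0,1)$.

Finally, $|F(s)-s|<1/4$ for small $\eta$. The equation defining $S'\cap B(s,1/4)$ involves only $S\cap B(s,3)$ and makes no reference to $P$. Its solutions lie in the closed affine span of $S\cap B(s,3)$, since $m(u)$ lies in this span and the image of $\Pi(u)$ is parallel to it.
\end{proof}

\section{Local covers}\label{S:local}

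This section contains the proof of Theorem C. Throughout, $\Lambda$ is fixed and $(M_i,p_i)$ is a sequence of complete pointed $n$-manifolds with
\begin{equation}\label{E:seq}
\sec\geq-\Lambda,\qquad\fint_{B(p_i,20)}|\Rm|\longrightarrow0 .
\end{equation}

\subsection{Choice of a base point}
The geodesic flow preserves the Liouville measure on $TM_i$. Therefore, for $0<\tau\leq1$,
\[
\int_{B(p_i,\tau)}\int_{\{v\in T_xM_i:\,|v|<13\}}\theta(v)\,dv\,dx\leq13^{n+2}\omega_n\int_{B(p_i,20)}|\Rm| .
\]
By the Bishop--Gromov inequality, $\vol B(p_i,20)\leq C(n,\Lambda,\tau)\vol B(p_i,\tau)$. Letting $\tau$ tend to $0$ slowly with $i$, we find points $x_i\in M_i$ with $d(x_i,p_i)\to0$ and
\begin{equation}\label{E:good}
\int_{\{v\in T_{x_i}M_i:\,|v|<13\}}\theta(v)\,dv\longrightarrow0 .
\end{equation}
From now on $x_i$ is the base point. By Lemma \ref{L:Jac}(1), the measure of the set of vectors with $|v|<13$ and positive index tends to zero. Thus \eqref{E:area} and Lemma \ref{L:Jac} give
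\begin{equation}\label{E:count}
\int_{M_i}m_0(y;r)\,dy\longrightarrow\omega_nr^n\quad(0<r\leq13),
\qquad
\int_{M_i}m_1(y;13)\,dy\longrightarrow0 .
\end{equation}

\subsection{Short loops}
The estimates \eqref{E:count} hold only on average. They nevertheless give exact information on every short loop, since a single bad loop can be placed in front of all paths at once.

\begin{lem}\label{L:stable}
For large $i$, the following hold.
\begin{itemize}
\item[(1)] If $\ell$ is a loop at $x_i$ of length less than $2$ and $\ell\sim_{11}\mathrm{const}$, then $\ell\sim_6\mathrm{const}$.
\item[(2)] If $c$ and $c'$ are paths from $x_i$ of length less than $1$ and $c\sim_{10}c'$, then $c\sim_7c'$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that (1) fails for a loop $\ell$. Let $c$ be any path from $x_i$ of length less than $2$. Then $\ell c$ has length less than $4$, and $\ell c\sim_{13}c$. On the other hand, $\ell c\not\sim_4c$, since otherwise
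\[
\ell\sim_6\ell cc^{-1}\sim_6cc^{-1}\sim_6\mathrm{const}.
\]
Hence every $\sim_{13}$-class containing a path of length less than $2$ contains at least two $\sim_4$-classes. Every $\sim_{13}$-class containing a path of length less than $4$ contains at least one. Therefore
\[
N(y;4,4)\geq N(y;4,13)+N(y;2,13)
\]
for all $y$. By Lemma \ref{L:Morse}, for almost every $y$,
\[
m_0(y;4)\geq m_0(y;4)+m_0(y;2)-2m_1(y;13).
\]
Thus $m_0(y;2)\leq2m_1(y;13)$, which contradicts \eqref{E:count} for large $i$.

To prove (2), observe that $cc'^{-1}\sim_{11}c'c'^{-1}\sim_{11}\mathrm{const}$. By (1), $cc'^{-1}\sim_6\mathrm{const}$, so $c\sim_7cc'^{-1}c'\sim_7c'$.
\end{proof}

\subsection{Construction of the cover}\label{S:construction}
Let $i$ be large. We define $\hM_i$ to be the set of classes $[c]$ of paths from $x_i$ of length less than $1$ under the relation $\sim_7$. By Lemma \ref{L:stable}, this is the same as the relation $\sim_{10}$. Let $\pi:\hM_i\to M_i$ be the endpoint map and let $\hx_i$ be the class of the constant path.

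Suppose that $c$ ends at $y$ and has length less than $1-\tau$, where $\tau$ is smaller than the injectivity radius at $y$. Let $U([c],\tau)$ be the set of classes $[c\sigma]$, where $\sigma$ is a geodesic from $y$ of length less than $\tau$. This set does not depend on the representative, because $c\sim_7c'$ implies $c\sigma\sim_8c'\sigma$. If $\sigma'$ is a very short geodesic starting at the end of $\sigma$, then $\sigma\sigma'$ can be straightened to a geodesic from $y$ through paths of length less than $\tau$. So the sets $U([c],\tau)$ form a basis for a topology, and $\pi$ maps each of them homeomorphically onto a ball.

This topology is Hausdorff. Indeed, suppose that $c$ and $c'$ end at the same point and that $U([c],\tau)$ meets $U([c'],\tau)$. Then $c\sigma\sim_7c'\sigma$ for some $\sigma$, so
\[
c\sim_8c\sigma\sigma^{-1}\sim_8c'\sigma\sigma^{-1}\sim_8c',
\]
and $[c]=[c']$. We give $\hM_i$ the metric for which $\pi$ is a local isometry.

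A path $c$ from $x_i$ of length less than $1$ has the unique lift $t\mapsto[c|_{[0,t]}]$. It follows that $d(\hx_i,[c])$ is the infimum of the lengths of the paths in $[c]$, and that $\exp_{\hx_i}$ is defined on the open unit ball. For $r\leq1$, the ball $B(\hx_i,r)$ has exactly $N(y;r,7)$ points over $y$. By Lemma \ref{L:Morse} and \eqref{E:count},
\begin{equation}\label{E:vol}
\vol B(\hx_i,r)\longrightarrow\omega_nr^n\qquad(0<r\leq1).
\end{equation}

The cover has local deck transformations.

\begin{lem}\label{L:deck}
Let $a,b\in B(\hx_i,1/4)$ with $\pi(a)=\pi(b)$. Then there is an injective local isometry $T:B(\hx_i,1/2)\to\hM_i$ with $\pi\circ T=\pi$ and $T(a)=b$.
\end{lem}

\begin{proof}
Write $a=[c_a]$ and $b=[c_b]$, where both paths have length less than $1/4$, and let $\ell=c_bc_a^{-1}$. For $c$ of length less than $1/2$, put $T[c]=[\ell c]$. If $c\sim_7c'$, then $\ell c\sim_8\ell c'$, so $T$ is well defined. If $\ell c\sim_7\ell c'$, then $c\sim_8\ell^{-1}\ell c\sim_8\ell^{-1}\ell c'\sim_8c'$, so $T$ is injective. The remaining assertions are immediate.
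\end{proof}

\subsection{Proof of Theorem C}
We first identify the limit of the covers.

\begin{prop}\label{P:limit}
The balls $B(\hx_i,1/9)$, with the distances and volume measures of $\hM_i$, converge in the measured Gromov--Hausdorff sense to the Euclidean ball of radius $1/9$.
\end{prop}

\begin{proof}
Identify $T_{\hx_i}\hM_i=T_{x_i}M_i$ with $\RR^n$, and let $B\subset\RR^n$ be the open ball of radius $1/4$. Let $\mathcal D_i\subset B$ be the open set of vectors lying strictly before the cut locus of $\hx_i$, and let $e_i$ be the restriction of $\exp_{\hx_i}$ to $\mathcal D_i$. It is injective, and its image is $B(\hx_i,1/4)$ minus a null set. Vectors in $\mathcal D_i$ have index zero, so $\int_{\mathcal D_i}|J-1|\to0$ by Lemma \ref{L:Jac}(2) and \eqref{E:good}. Together with \eqref{E:vol}, this shows that the measure of $B\setminus\mathcal D_i$ tends to zero.

By Toponogov's theorem, $e_i$ is $C$-Lipschitz with respect to the Euclidean distance on $\mathcal D_i$, where $C=C(\Lambda)$. After passing to a subsequence, the closed balls of radius $1/4$ about $\hx_i$ converge to a compact metric space $Y$, and the maps $e_i$ converge to a Lipschitz surjection $e:\overline B\to Y$ with $d(e(0),e(v))=|v|$. The volume measures converge to the image of Lebesgue measure under $e$. It suffices to show that $e$ preserves distances on the ball of radius $1/9$.

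We first show that $e$ is $1$-Lipschitz. By \eqref{E:good}, there are numbers $\theta_i\to0$ such that the open sets $\mathcal G_i=\{v\in\mathcal D_i:\theta(v)<\theta_i\}$ have asymptotically full measure in $B$. On $\mathcal G_i$ we have $\|de_i\|\leq1+3\theta_i$. Given $v,v'\in B$, Fubini's theorem provides $v_i\to v$ and $v_i'\to v'$ in $\mathcal G_i$ such that the length of the part of the segment $[v_i,v_i']$ outside $\mathcal G_i$ tends to zero. Choose finitely many disjoint closed subintervals in $\mathcal G_i$ that cover the segment up to a length tending to zero. Using the bound on $de_i$ along these intervals and the Lipschitz constant $C$ across the gaps, we obtain $d(e(v),e(v'))\leq|v-v'|$.

For the opposite inequality, fix $\beta\in(0,1)$ and let $|v|,|v'|\leq2/9$. Suppose that, for some small $s>0$,
\[
d(e(v),e(v'))\leq s\qquad\text{and}\qquad|v-v'|\geq(1+\beta)s .
\]
The preimage of $B(e(v),2s)$ contains $B(v,2s)\cup B(v',s)$, and $B(v',s)$ contains a ball of radius $\beta s/2$ disjoint from $B(v,2s)$. On the other hand, by Bishop's inequality in $\hM_i$, this preimage has measure at most $\omega_n(2s)^n(1+C's^2)$, with $C'=C'(n,\Lambda)$. Hence $(\beta/4)^n\leq C's^2$, which is false for small $s$. So, for all small $s$, the inequality $d(e(v),e(v'))\leq s$ implies $|v-v'|<(1+\beta)s$.

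Two points of $Y$ within distance $1/9$ of $e(0)$ are joined by a shortest path that stays within distance $2/9$ of $e(0)$. Subdividing this path into short pieces of equal length, we get $|v-v'|\leq(1+\beta)\,d(e(v),e(v'))$ whenever $|v|,|v'|\leq1/9$. Since $\beta$ is arbitrary, the proposition follows.
\end{proof}

If Theorem C were false for some $n$, $\Lambda$ and $\delta$, there would be a sequence of counterexamples satisfying \eqref{E:seq}. Let $\hp_i\in\hM_i$ be the class of a minimal geodesic from $x_i$ to $p_i$. Then $d(\hx_i,\hp_i)\to0$. For large $i$, assertion (1) holds by Subsection \ref{S:construction} and assertion (2) by Proposition \ref{P:limit}. This is a contradiction.
\qed

\section{Closed manifolds}\label{S:closed}

In this section we prove Theorem A and its corollaries. The idea is to smooth the metric of $\hM_i$ in a way that commutes with the local deck transformations, and then to apply Theorem \ref{T:GR}.

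\subsection{Proof of Theorem A}
We begin by fixing constants that depend only on $n$. Choose a smooth, nonincreasing function $\varphi:[0,\infty)\to[0,\infty)$ that is equal to a positive constant near $0$ and vanishes on $[1/100,\infty)$. Define
\[
\Phi:\RR^n\to L^2(\RR^n),\qquad\Phi(z)=\varphi(|z-\cdot|).
\]
By symmetry, after multiplying $\varphi$ by a constant, $\Phi$ is a smooth isometric immersion. The number $\|\Phi(z)-\Phi(z')\|$ depends only on $t=|z-z'|$. It is positive for $t>0$, constant for large $t$, and asymptotic to $t$ as $t\to0$.

Let $\Pi_z$ be the orthogonal projection onto the image of $d\Phi_z$, and let $\eta$ be as in Lemma \ref{L:smooth}. We can choose $\rho\in(0,10^{-5})$ so small that
\begin{equation}\label{E:model}
\begin{aligned}
\|\Pi_z-\Pi_{z'}\|&<\eta/10&&\text{if }d(z,z')\leq200\rho,\\
\|\Phi(z)-\Phi(z')\|&>30\rho&&\text{if }d(z,z')\geq40\rho .
\end{aligned}
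\end{equation}
Finally, fix $D\in(0,\rho/10)$ with $9D^2\leq\varepsilon_0(n)\rho^2$.

Suppose now that Theorem A fails for some $n$ and $\Lambda$. After rescaling, we obtain closed manifolds $M_i$, none of them diffeomorphic to an infranilmanifold, with
\[
\diam M_i=D,\qquad\sec\geq-\Lambda D^{-2},\qquad\fint_{M_i}|\Rm|\to0 .
\]
The results of Section \ref{S:local} apply, with $\Lambda D^{-2}$ in place of $\Lambda$.

\medskip
\noindent\emph{Step 1. The embedding.} Define
\[
\Phi_i:B(\hx_i,1/50)\to L^2(\hM_i),\qquad\Phi_i(z)=\varphi(d(z,\cdot)).
\]
For each $z$, the function $d(\cdot,w)$ is smooth at $z$ for almost every $w$ in the support of $\Phi_i(z)$. By dominated convergence, $\Phi_i$ is of class $C^1$, and
\[
d\Phi_i(v)(w)=-\varphi'(d(z,w))\,\langle v,u_{zw}\rangle,\qquad v\in T_z\hM_i,
\]
where $u_{zw}$ is the direction at $z$ of a minimal geodesic to $w$.

Suppose that $z_i\to z$, $w_i\to w$ and $w_i'\to w'$ under the convergence of Proposition \ref{P:limit}, where $w$ and $w'$ are distinct from $z$ and within distance $1/100$ of it. We claim that the angle between $u_{z_iw_i}$ and $u_{z_iw_i'}$ converges to the Euclidean angle $\alpha=\angle wzw'$. Toponogov's theorem, applied to short initial pieces of the two geodesics, shows that the lower limit is at least $\alpha$. Now choose $w_i^-\to2z-w$. For the same reason, the angles that $u_{z_iw_i^-}$ makes with $u_{z_iw_i}$ and $u_{z_iw_i'}$ have lower limits at least $\pi$ and $\pi-\alpha$. The three angles between three unit vectors add up to at most $2\pi$, and the claim follows.

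Consequently, there are linear isometries $T_{z_i}\hM_i\cong\RR^n$ under which $u_{z_iw_i}\to(w-z)/|w-z|$ for all such sequences $w_i$. The volume measures converge as well. So, given two convergent sequences $z_i$ and $z_i'$, all inner products among the values and first derivatives of $\Phi_i$ at $z_i$ and $z_i'$ converge to the corresponding ones for $\Phi$. By compactness we conclude that, for large $i$, the differential of $\Phi_i$ multiplies lengths by factors in $[0.99,1.01]$, and both inequalities in \eqref{E:model} hold for $\Phi_i$. We fix such an $i$ and drop it from the notation for $M_i$, $\hM_i$ and $\hx_i$.

\medskip
\noindent\emph{Step 2. The image is a graph.} Let $P$ be the image of $d\Phi_i$ at $\hx$, and let $h:B(\hx,200\rho)\to P$ be the orthogonal projection of $\Phi_i-\Phi_i(\hx)$ to $P$. The differential of $h$ multiplies lengths by factors in $[0.9,1.1]$. Lifting radial segments, we obtain a $C^1$ right inverse $k$ of $h$, defined on the ball of radius $100\rho$ in $P$, with $k(0)=\hx$. If $z\in B(\hx,40\rho)$, then $h$ maps a minimal geodesic from $\hx$ to $z$ into the domain of $k$. By uniqueness of lifts, $k(h(z))=z$.

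Let $\Psi=\rho^{-1}(\Phi_i-\Phi_i(\hx))$, and let $S$ be the image under $\Psi\circ k$ of the ball of radius $10\rho$ in $P$. Then $S$ is a graph over the ball of radius $10$ in $P$, with slope at most $\eta$. By the second inequality in \eqref{E:model}, every value of $\Psi$ of norm less than $10$ is attained in $B(\hx,40\rho)$ and therefore lies in $S$. Let $S'$ and $F$ be given by Lemma \ref{L:smooth}.

Since $D<\rho/10$, the map $F\circ\Psi$ is defined on $B(\hx,2D)$, and it is a $C^1$ local diffeomorphism to $S'$. We use it to pull back the smooth structure of $S'$ and $\rho^2$ times its metric. This gives a new smooth structure on $B(\hx,2D)$, compatible with the original $C^1$ structure, and a metric $g'$ that is smooth with respect to it. The metric $g'$ satisfies $|\sec|\leq\rho^{-2}$, and $g'$-lengths are at most three times the original ones.

\medskip
\noindent\emph{Step 3. Descent to $M$.} Let $a,b\in B(\hx,2D)$ with $\pi(a)=\pi(b)$, and let $T$ be as in Lemma \ref{L:deck}. Being an injective local isometry, $T$ maps $B(z,r)$ bijectively onto $B(Tz,r)$ for $z\in B(a,1/100)$ and $r\leq1/5$. It thus induces a linear isometry
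\[
U:L^2(B(a,1/10))\to L^2(B(b,1/10))
\]
with $U\Phi_i(z)=\Phi_i(Tz)$ for $z\in B(a,1/100)$.

By \eqref{E:model}, the set $S\cap B(\Psi(a),3)$ is the part of $\Psi(B(a,40\rho))$ within distance $3$ of $\Psi(a)$, and likewise for $b$. So the affine isometry induced by $U$ carries $S\cap B(\Psi(a),3)$ onto $S\cap B(\Psi(b),3)$. By the last assertion of Lemma \ref{L:smooth}, $T$ preserves the new smooth structure and the metric $g'$ near $a$.

The map $\pi:B(\hx,2D)\to M$ is onto, because $\diam M=D$. Hence the new smooth structure and $g'$ descend to $M$. The resulting closed Riemannian manifold $M'$ satisfies
\[
\diam(M')^2\,|\sec|\leq9D^2\rho^{-2}\leq\varepsilon_0(n).
\]
By Theorem \ref{T:GR}, $M'$ is diffeomorphic to an infranilmanifold. The identity map is a $C^1$ diffeomorphism from $M$ to $M'$, so $M$ and $M'$ are diffeomorphic. This is a contradiction.
\qed

\subsection{Proof of the corollaries}
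Suppose that $\sec\geq-\varepsilon$. Every $2$-plane is a coordinate plane of some orthonormal basis. The numbers $\sec+\varepsilon$ on the coordinate planes are nonnegative and add up to $\frac12\scal+\binom n2\varepsilon$. Therefore
\begin{equation}\label{E:RmScal}
|\Rm|\leq\tfrac12\scal+n^2\varepsilon .
\end{equation}

\begin{proof}[Proof of Corollary \ref{C:scal}]
Normalize so that $\diam M=1$. If $\fint\scal<\varepsilon$, then \eqref{E:RmScal} gives $\fint|\Rm|\leq(n^2+1)\varepsilon$. For small $\varepsilon$, Theorem A applies with $\Lambda=1$. For the last assertion, recall that an infranilmanifold is aspherical, and that a closed aspherical manifold of nonnegative curvature is flat \cite{ChGr}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:psc}]
Normalize so that $\diam M=1$, let $\varepsilon_1\leq1$ be a constant as in Corollary \ref{C:scal}, and assume that $\varepsilon\leq\varepsilon_1$. Suppose that $M$ is not diffeomorphic to an infranilmanifold. The function $V=\scal+n(n-1)\varepsilon$ is nonnegative, with $\fint V\geq\varepsilon_1$ and $\fint V^q\leq(A+n^2)^q$. Hence there is $K=K(n,q,A)$ such that $V_K=\min(V,K)$ has average at least $\varepsilon_1/2$.

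Let $u$ be a smooth function with average $\bar u$. The Poincar\'e inequality $\fint(u-\bar u)^2\leq C(n)\fint|\nabla u|^2$ holds by \cite{LY}, and
\[
\frac{\varepsilon_1}{2}\,\bar u^2\leq\fint V_K\bar u^2\leq2\fint Vu^2+2K\fint(u-\bar u)^2 .
\]
It follows that $\fint(|\nabla u|^2+Vu^2)\geq c\fint u^2$ for some $c=c(n,q,A)>0$. If $n(n-1)\varepsilon<c$, the conformal Laplacian $-\frac{4(n-1)}{n-2}\Delta+\scal$ is positive. Its first eigenfunction then defines a conformal metric of positive scalar curvature.

If $M$ is spin, then $\hat A(M)=0$ by Lichnerowicz's theorem (cf. \cite{LM}). An infranilmanifold also has $\hat A=0$, since it is finitely covered by a parallelizable manifold.
\end{proof}

\subsection{Examples}

\begin{example}\label{E:K3}
The lower bound on sectional curvature in Theorem A cannot be replaced by a bound on Ricci curvature. The Kummer construction gives Ricci-flat metrics on the simply-connected K3 surface that converge to the flat orbifold $T^4/\{\pm1\}$, smoothly away from its sixteen singular points (cf. \cite{Do}). By the Gauss--Bonnet--Chern formula, $\int|\Rm|^2$ stays bounded. Outside sets of arbitrarily small volume, $|\Rm|$ tends to zero uniformly. By H\"older's inequality, $\fint|\Rm|^q\to0$ for every $q<2$. The same construction can be carried out with $T^{2m}/\{\pm1\}$ when one asks only for small curvature in $L^q$ with $q<m$, but the four-dimensional case suffices here.
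\end{example}

\begin{example}
The exponent $1$ in Theorem A cannot be lowered, even in nonnegative curvature. Round off the vertices of the boundary of a cube, viewed as a surface with eight cone points. This gives metrics on $S^2$ with curvature $K\geq0$, with diameter and area bounded above and below, and with $K$ supported on a set of area $a\to0$. For $q<1$, H\"older's inequality gives $\int K^q\leq(4\pi)^qa^{1-q}\to0$. Products with a flat torus give examples in every dimension.

In these examples the curvature concentrates in codimension two, on a set of vanishing capacity. This is the reason why Corollary \ref{C:scal} does not by itself give a uniform lower bound for the conformal Laplacian, and why we assume $q>1$ in Corollary \ref{C:psc}.
\end{example}

\section{Open manifolds}\label{S:open}

\subsection{Proof of Theorem B}
Let $\varepsilon$ be the constant of Theorem C for $n$, $\Lambda=0$ and $\delta$, and suppose that $\kappa(M)\leq\varepsilon$. There are radii $r_j\to\infty$ with $r_j^2\fint_{B(p,20r_j)}\scal\leq\varepsilon$. By \eqref{E:RmScal}, Theorem C applies to the metric rescaled by $r_j^{-2}$. Scaling back, we obtain local isometries $(\hM_j,\hp_j)\to(M,p)$ such that the closed ball of radius $r_j/2$ about $\hp_j$ is compact and
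\[
\vol B(\hp_j,r_j/10)\geq(1-\delta)\,\omega_n(r_j/10)^n .
\]
Fix $R>0$. Since $\hM_j$ is nonnegatively curved, the Bishop--Gromov inequality gives $\vol B(\hp_j,R)\geq(1-\delta)\omega_nR^n$ for large $j$.

There is a number $W$, depending on $M$, $p$ and $R$, with the following property: if two paths from $p$ of length at most $R$ are homotopic with fixed endpoints, then they are homotopic through paths of length at most $W$. Indeed, the loops at $\tilde p$ in $\tilde M$ with length at most $2R$ and constant speed form a precompact set in the uniform topology. Uniformly close loops in this set are homotopic through loops of bounded length, and each of finitely many loops is contractible.

When $r_j/2>W$, all these homotopies lift to $\hM_j$. Lifting paths therefore defines a local isometry from $B(\tilde p,R)\subset\tilde M$ onto $B(\hp_j,R)$. Hence
\[
\vol B(\tilde p,R)\geq\vol B(\hp_j,R)\geq(1-\delta)\omega_nR^n,
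\]
which proves (1). If $\kappa(M)=0$, this holds for every $\delta>0$. By the equality case of Bishop's inequality, $\tilde M$ is isometric to $\RR^n$, which proves (2).
\qed

\subsection{Examples}

\begin{example}
The rate $o(r^{-2})$ in Theorem B(2) cannot be improved to $O(r^{-2})$, however small the constant. Let $c\in(0,1)$, and let $f$ be a smooth concave function with $f(r)=r$ near $0$ and $f'(r)=c$ for large $r$. The metric $dr^2+f(r)^2g_{S^{n-1}}$ on $\RR^n$ is nonnegatively curved and not flat. A direct computation shows that $\kappa$ is finite and tends to $0$ as $c\to1$.
\end{example}

\begin{example}
One must pass to a cover in Theorem B(1) and in Theorem C, as the flat manifolds $\RR\times T^{n-1}$ with arbitrarily small torus show. Nonnegative Ricci curvature is not enough for Theorem B, even if $\scal$ is replaced by $|\Rm|$. The Eguchi--Hanson metric on $T^*S^2$ is Ricci-flat and not flat, has Euclidean volume growth, and satisfies $|\Rm|=O(r^{-6})$. So $r^2\fint_{B(p,r)}|\Rm|\to0$.
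\end{example}

\end{document}
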